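# Integer Cubic Programming in Fixed Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** With a fixed number of variables, a linear function can be minimized over the integer points of a polyhedron in polynomial time. For polynomials of degree four the problem is NP-hard already in the plane. Cubic polynomials are known to be tractable in the plane, and we study them in dimension three and higher.

There are two questions: is the problem tractable when the polyhedron is *bounded*, and is it tractable when the polyhedron is *unbounded*? The answers differ.

Our main result is a polynomial-time algorithm that *exactly* minimizes any cubic polynomial over the integer points of a polytope, in every fixed dimension. On unbounded polyhedra the problem is NP-hard with three variables and three inequalities. This completes the classification of integer polynomial minimization by degree and dimension. The algorithm also handles quartics with a non-positive leading form, and mixed-integer problems to high accuracy.

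## 1 Introduction

Lenstra [Len83] showed that integer linear programs with a constant number of variables can be solved in polynomial time. How far this extends to polynomial objectives is a basic question in integer optimization. Convex polynomials remain tractable [KP00]. Without convexity, a quartic in two variables can express an NP-complete problem about quadratic congruences [MA78, DHKW06].

In the plane, Del Pia and Weismantel [DW14] solved the quadratic case, and Del Pia, Hildebrand, Weismantel and Zemmer [DHWZ16] solved the cubic case. Their methods are two-dimensional and leave dimension three open. In this paper we settle the cubic case in every fixed dimension $n$. The table gives the complexity of deciding whether the minimum is at most a given number, with our main results in bold.

| Degree | $n=2$ | fixed $n\ge3$, polytopes | fixed $n\ge 3$, all polyhedra |
|---|---|---|---|
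| $\le 2$ | P | P | P |
| $3$ | P | **P** (Theorem 3.6) | **NP-hard** (Theorem 4.1) |
| $\ge4$ | NP-hard | NP-hard | NP-hard |

**Computing the Minimum.** Our method resembles one that Chen, Lu, Sun, Tang, Wang and Zhu [CLS+11] used to compute equilibria in social networks. They group probability vectors by their *structure*, which records the tight constraints, and visit only polynomially many structures. Within a structure, either the free coordinates are stable and the problem is easy, or an unstable direction can be followed to the boundary, so the solution cannot stay in that structure. For symmetric influences, their stability condition says that a quadratic potential is strictly convex on the free coordinates.

We borrow the idea of following an unstable direction. For integer points, tight constraints do not determine whether a direction can be followed, since an integer step may leave the polytope. We therefore record every slack up to a factor of two. An optimal point is then stable along the line to any integer point with the same structure. Up to degree three, this is enough to locate the optimum by gradient cuts. Monotonicity bounds the number of structures in [CLS+11]; here the fixed dimension does.

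**Unbounded Polyhedra.** For quadratics, the decision problem on a polyhedron reduces to the one on a polytope, because small solutions exist [DDM17]. This fails for cubics. The norm form of a complex cubic field is positive on a cone, and it takes the value $1$ there exactly at units. We construct a field in which one congruence on these units encodes a satisfiability problem.

### 1.1 Related Work

**Non-convex objectives.** The closest result is the planar theorem of [DHWZ16]. In fixed dimension there are approximation schemes for maximizing non-negative polynomials [DHKW06, DHKW08] and for certain indefinite quadratic forms [HWZ16]. Their running time is polynomial in $1/\varepsilon$, so they do not give exact polynomial-time algorithms. Lokshtanov [Lok15] solves the quadratic case when the dimension and the matrix entries are bounded.

We also recall 2026 preprints of Ari and Hildebrand [AH26] on the quadratic case. As we remember them, they use integer directions of negative curvature and covers by parallelepipeds, and reach polynomial time in fixed dimension. We have not been able to consult them. We claim no priority for degree two or for the argument of Lemma 3.2, and our proofs do not depend on these preprints.

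**Reflections and cuts.** Grouping integer points by dyadic slacks, so that reflections stay feasible, is the method of Hayes and Larman [HL83] and Cook, Hartmann, Kannan and McDiarmid [CHKM92] for counting vertices of integer hulls. Minimization by queries at integer points is known for convex functions [BO17] and for discrete convic functions [VGZC20]. We give a short version suited to our cuts. Ahmadi and Zhang [AZ22] found hidden convexity among the real local minima of cubics.

**Other works.** Coding truth assignments by residues modulo small primes goes back to Stockmeyer and Meyer [SM73]. Blondel and Portier [BP02] used it for linear recurrences of growing order, whereas we need order three. Lemma C.2 follows Artin's classical estimate for cubic units. Cubics with irrational minimizers appear in [BDH23], and exponentially long optimal solutions in higher degree appear in [DHWZ16].

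## 2 Model and Structures

The number of variables $n$ and the degree are constants throughout, and $O(\cdot)$ hides dependence on them.

- **Constraints:** $P=\{x\in\mathbb R^n: a_i\cdot x\le b_i,\ i\in[m]\}$, with $a_i\in\mathbb Z^n$ and $b_i\in\mathbb Z$. We call $P$ a *polytope* if it is bounded.
- **Slack:** $s_i(x)=b_i-a_i\cdot x$.
- **Objective:** a polynomial $f$ with integer coefficients. *Cubic* means of degree at most three.
- **Size:** all numbers are written in binary, and $L$ is the input length. Rational data can be scaled to integers.

**Definition 2.1.** The *minimization problem* on a polytope is to find a minimizer of $f$ on $P\cap\mathbb Z^n$, or to report that this set is empty. The *threshold problem* on a polyhedron is to decide, for a given integer $\tau$, whether some $x\in P\cap\mathbb Z^n$ has $f(x)\le\tau$.

We use the following known results.

**Fact 2.2.** *Let $n$ be fixed.*

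a) *For a polytope $P$, an integer $R\ge2$ with $P\subseteq[-R,R]^n$ can be computed in polynomial time* [Sch86].

b) *Whether a rational polyhedron contains an integer point can be decided in polynomial time* [Len83].

c) *For a rational polytope $Q$ given by inequalities, the vertices of $\operatorname{conv}(Q\cap\mathbb Z^n)$ can be listed in polynomial time* [CHKM92, Har89].

d) *Any $h$ affine functions on $\mathbb R^n$ realize $O(h^n)$ sign vectors in $\{-,0,+\}^h$* [Mat02].

Until Section 4, $P$ is a polytope.

**Definition 2.3 (Structure).** For $x\in P\cap\mathbb Z^n$, define the *structure* $S(x)\in\mathbb Z^m$ by

$$[S(x)]_i=\begin{cases}0,& s_i(x)=0,\\ 2^{\lfloor\log_2 s_i(x)\rfloor},& s_i(x)\ge1.\end{cases}$$

The *cell* of a structure $\sigma$ is the polytope

$$C_\sigma=\{y\in\mathbb R^n:\ \sigma_i\le s_i(y)\le2\sigma_i\ \text{ for all } i\in[m]\}.$$

Thus $x\in C_{S(x)}\subseteq P$. We need two properties of cells, both in the spirit of [CHKM92]. Their proofs are in Appendix A.

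**Lemma 2.4.**

a) *If $y,z\in C_\sigma$, then $2y-z\in P$.*

b) *The structures of all points of $P\cap\mathbb Z^n$ can be listed in polynomial time.*

## 3 The Main Algorithm

Given an integer point $z$, the *gradient cut* at $z$ is the inequality

$$\nabla f(z)\cdot(x-z)\le-1. \tag{1}$$

For integer $x$ it is equivalent to $\nabla f(z)\cdot(x-z)<0$. If $f$ is convex and $z$ is not optimal, every minimizer satisfies it. We show that the same cuts can be used for non-convex cubics.

### 3.1 Two counter examples for gradient cuts

Let $f(x)=-x^2$ and $P=[-2,3]$. The cut at $z=-1$ keeps only $x=-2$, and loses the minimizer $3$. Here the direction from $z$ to the minimizer has negative curvature, and the boundary prevents us from following it further. Cells will remove this obstacle.

Now let $f(x)=x^2(2x-3)^2$, whose only integer minimizer is $0$. Since $f'(1)=-2$, the cut at $z=1$ loses this minimizer however far away the boundary is. We will see that this second obstacle cannot occur below degree four.

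### 3.2 Outline of the algorithm

**Definition 3.1.** A cell $C$ is *safe* if it contains a minimizer $x^*$ of $f$ on $P\cap\mathbb Z^n$ that satisfies (1) for every $z\in C\cap\mathbb Z^n$ with $f(z)>f(x^*)$.

We search each cell with gradient cuts until none of its integer points is left, and return the best point at which a cut was made. We never test whether a cell is safe. Two difficulties have to be addressed.

- First, safety only concerns cuts at integer points, and the remaining region may have no integer point near its center. We handle one residue class at a time, which makes suitable averages integral.
- Second, we must show that a safe cell exists, although $f$ need not be convex on any open set.

Section 3.3 describes the search and proves safety for quadratics. Section 3.4 proves safety in general.

### 3.3 Quadratic case

The following lemma is the integer counterpart of the stability condition in [CLS+11]. The lemmas of this section are proved in Appendix B.

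**Lemma 3.2.** *Let $f$ be quadratic, let $x^*$ be a minimizer, and let $C=C_{S(x^*)}$. Then $(z-x^*)^T\,\nabla^2f\,(z-x^*)\ge0$ for every $z\in C\cap\mathbb Z^n$, and $C$ is safe.*

We now describe the search in a cell $C$. It is defined for $f$ of any fixed degree. Let $M=(n+1)!$. For each $r\in\{0,\dots,M-1\}^n$, start from $Q=C$ and repeat the following steps while $Q\cap(r+M\mathbb Z^n)$ is non-empty.

**Step 1:** *List the vertices of $K=\operatorname{conv}(Q\cap(r+M\mathbb Z^n))$, and let $k=\dim K$.*

**Step 2:** *Among these vertices choose $v_0,\dots,v_k$ spanning a simplex of largest $k$-dimensional volume. Record the point $z=(v_0+\dots+v_k)/(k+1)$.*

**Step 3:** *Add the gradient cut at $z$ to the description of $Q$.*

The points $v_j$ are congruent modulo $M$, and $k+1$ divides $M$. Hence $z$ is an integer point of $C$, though it may lie in another residue class. It is also central enough in $K$ that every cut through it removes a constant fraction of the volume.

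**Lemma 3.3.** *The search in any cell takes polynomial time. If the cell is safe, one of the recorded points is a minimizer.*

Lemmas 2.4, 3.2 and 3.3 solve the quadratic case. The pseudocode is given as Algorithm 1 in Appendix B.

### 3.4 General case

For a cubic, curvature changes along the line from $x^*$ to $z$, so stability at $x^*$ alone does not control the gradient at $z$. However, Lemma 2.4a allows one more step beyond each end of the segment. Put $p(t)=f(x^*+t(z-x^*))$. The parameters $t=-1,0,1,2$ all give feasible integer points, and every univariate cubic satisfies

$$6p'(1)=\big[p(-1)-p(0)\big]+3\big[p(1)-p(0)\big]+2\big[p(2)-p(0)\big]. \tag{2}$$

Each bracket is non-negative because $x^*$ is optimal. In higher degree the identity has an error term, whose sign is given by a fourth derivative.

**Definition 3.4.** A polynomial $f$ is *fourth-order concave* on $P$ if $\frac{d^4}{dt^4}f(x+tu)\big|_{t=0}\le0$ for all $x\in P$ and $u\in\mathbb R^n$.

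Every cubic is fourth-order concave, since these derivatives vanish.

**Lemma 3.5.** *Let $f$ be fourth-order concave on $P$, let $x^*$ be a minimizer, and let $C=C_{S(x^*)}$. For every $z\in C\cap\mathbb Z^n$,*

$$\nabla f(z)\cdot(z-x^*)\ \ge\ \tfrac12\big(f(z)-f(x^*)\big).$$

*In particular, $C$ is safe.*

By Lemma 2.4b, Algorithm 1 lists all cells in polynomial time. If $P\cap\mathbb Z^n$ is non-empty, one of them is safe by Lemma 3.5. By Lemma 3.3, all searches take polynomial time and a minimizer is recorded. Every recorded point is feasible, so the best one is optimal. This proves our main result.

**Theorem 3.6.** *For every fixed $n$, Algorithm 1 minimizes any cubic polynomial over the integer points of a polytope in $\mathbb R^n$, exactly and in polynomial time. The same holds for polynomials of any fixed degree that are fourth-order concave on the polytope.*

## 4 Extensions

We first show that boundedness is necessary. In the plane, cubics can be minimized on all polyhedra [DHWZ16], so the dimension in the next theorem is the smallest possible unless P = NP. Its proof is in Appendix C.1.

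**Theorem 4.1.** *The threshold problem for cubic polynomials is NP-hard for $n=3$. This holds even if $P$ is given by three inequalities and the minimum of $f$ on $P\cap\mathbb Z^3$ is attained.*

For quartics on polytopes, fourth-order concavity gives the exact border of tractability in terms of the leading form. We can also allow continuous variables. The remaining statements are proved in Appendix C.2.

**Theorem 4.2.** *Fix an integer quartic form $F$ in $k$ variables, and fix $n>k$. Consider minimizing $F(x_1,\dots,x_k)+g(x)$ over the integer points of a polytope in $\mathbb R^n$, where the polytope and the cubic $g$ are the input. This can be done in polynomial time if $F\le0$ on $\mathbb R^k$, and is NP-hard otherwise.*

**Theorem 4.3.** *Let $n$ be fixed, $f$ cubic and $P$ a polytope, and require only a given subset of the variables to be integral. If the problem is feasible, a feasible point with value within $\varepsilon\in(0,1)$ of the minimum can be found in time polynomial in $L$ and $\log(1/\varepsilon)$.*

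**Corollary 4.4.** *For every fixed degree and every fixed $n\ge2$, the threshold problem has the complexity shown in the table of Section 1.*

We do not know whether the cubic threshold problem on unbounded polyhedra is decidable.

---

# Appendix

## A Missing Proofs in Section 2

**Lemma 2.4 (restated).** *a) If $y,z\in C_\sigma$, then $2y-z\in P$. b) All structures can be listed in polynomial time.*

*Proof.* a) For each $i$ we have $s_i(2y-z)=2s_i(y)-s_i(z)\ge2\sigma_i-2\sigma_i=0$.

b) By Fact 2.2a we can compute a polynomially bounded $J$ such that all slacks on $P$ are at most $2^J$. Every entry of a structure belongs to $\Theta=\{0,1,2,4,\dots,2^J\}$. The vector $S(x)$ is determined by the signs of the $m(J+2)$ affine functions $s_i(x)-\ell$ with $\ell\in\Theta$. By Fact 2.2d there are polynomially many structures.

We list their prefixes in order of length. Given the prefixes of length $i-1$, extend each by every $\ell\in\Theta$, and keep the extensions realized by a point of $P\cap\mathbb Z^n$. For integer $x$, the condition $[S(x)]_i=\ell$ reads $s_i(x)=0$ if $\ell=0$, and $\ell\le s_i(x)\le2\ell-1$ otherwise. So each test is an instance of Fact 2.2b. At every length we keep at most as many prefixes as there are structures. ∎

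## B Missing Proofs in Section 3

**Algorithm 1** StructureSearch$(P,f)$

```
 1  list all structures; if there are none, return "infeasible"
 2  M ← (n+1)!;  Z ← ∅
 3  for each structure σ and each r in {0,…,M−1}^n do
 4      Q ← C_σ
 5      while Q ∩ (r + Mℤ^n) ≠ ∅ do
 6          K ← conv(Q ∩ (r + Mℤ^n));  k ← dim K
 7          v_0,…,v_k ← vertices of K spanning a largest k-simplex
 8          z ← (v_0 + … + v_k)/(k+1);  Z ← Z ∪ {z}
 9          Q ← Q ∩ {x : ∇f(z)·(x − z) ≤ −1}
10  return a point of Z with the smallest value of f
```

**Lemma 3.2 (restated).** *Let $f$ be quadratic, let $x^*$ be a minimizer, and let $C=C_{S(x^*)}$. Then $(z-x^*)^T\nabla^2f\,(z-x^*)\ge0$ for every $z\in C\cap\mathbb Z^n$, and $C$ is safe.*

*Proof.* Let $u=z-x^*$. Both $x^*+u$ and $x^*-u$ are integer points of $P$, the second by Lemma 2.4a. Hence

$$u^T\nabla^2f\,u=f(x^*+u)+f(x^*-u)-2f(x^*)\ge0.$$

Expanding $f$ at $z$ now gives $f(x^*)\ge f(z)+\nabla f(z)\cdot(x^*-z)$. If $f(z)>f(x^*)$, the last term is a negative integer, which is (1). ∎

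**Lemma 3.3 (restated).** *The search in any cell takes polynomial time. If the cell is safe, one of the recorded points is a minimizer.*

*Proof.* Fix a residue class and consider one round. If $k=0$, then $z$ is the only remaining point of the class, and the cut removes it.

Let $k\ge1$, and let $\lambda_0(x),\dots,\lambda_k(x)$ be the barycentric coordinates of $x\in K$ with respect to $v_0,\dots,v_k$. Replacing $v_j$ by a vertex $v$ of $K$ multiplies the volume of the simplex by $|\lambda_j(v)|$. By maximality, $\lambda_j\le1$ on all vertices, and hence on $K$.

Consider the map

$$h(x)=z-\frac{x-z}{k}.$$

For $x\in K$, the $j$-th barycentric coordinate of $h(x)$ is $(1-\lambda_j(x))/k\ge0$. So $h(K)\subseteq K$.

Let $K^-=\{x\in K:\nabla f(z)\cdot(x-z)<0\}$. This convex set contains the polytope of the next round. On $h(K^-)$ we have $\nabla f(z)\cdot(x-z)>0$, so $K^-$ and $h(K^-)$ are disjoint subsets of $K$. Therefore

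$$(1+k^{-k})\operatorname{vol}_k(K^-)\le\operatorname{vol}_k(K).$$

Thus each round empties the class, lowers $\dim K$, or divides the volume of $K$ by at least $1+n^{-n}$.

A $k$-dimensional polytope with integer vertices has volume at least $1/k!$, because the Gram determinant of independent integer vectors is a positive integer. The volume of $K$ is at most $(2R\sqrt n)^k$, by its diameter. So there are $O(\log R)$ rounds for each dimension and each of the $M^n$ classes.

Every recorded $z$ is an integer point of $[-R,R]^n$. Each cut therefore has polynomial bit length, independently of the earlier cuts. After the substitution $x=r+Mx'$, the loop test and Step 1 are instances of Facts 2.2b and 2.2c. Step 2 compares the Gram determinants of polynomially many tuples. This proves the time bound.

Finally, let the cell be safe, with $x^*$ as in Definition 3.1. The loop for the class of $x^*$ ends with no point of that class left. So $x^*$ violates the cut at some recorded $z\in C\cap\mathbb Z^n$. By safety $f(z)\le f(x^*)$, and $z$ is a minimizer. ∎

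**Lemma 3.5 (restated).** *Let $f$ be fourth-order concave on $P$, let $x^*$ be a minimizer, and let $C=C_{S(x^*)}$. Then $\nabla f(z)\cdot(z-x^*)\ge\frac12(f(z)-f(x^*))$ for every $z\in C\cap\mathbb Z^n$, and $C$ is safe.*

*Proof.* Let $p(t)=f(x^*+t(z-x^*))$. By Lemma 2.4a, the integer points $2x^*-z$ and $2z-x^*$ lie in $P$. Hence $p(-1)\ge p(0)$ and $p(2)\ge p(0)$. The segment between these points also lies in $P$, so $p^{(4)}\le0$ on $[-1,2]$.

Identity (2) holds for the polynomials $1,t,t^2,t^3$, where both sides equal $0,6,12,18$ respectively. By linearity it holds for all cubics. Applying it to the cubic $c$ that agrees with $p$ at $-1,0,1,2$ gives

$$c'(1)\ge\tfrac12\big(p(1)-p(0)\big).$$

It remains to show $p'(1)\ge c'(1)$. Let $\omega(t)=(t+1)t(t-1)(t-2)$, so that $\omega'(1)=-2$. Choose $\kappa$ with $p'(1)=c'(1)-2\kappa$. Then $p-c-\kappa\omega$ vanishes at $-1,0,1,2$, and its zero at $1$ is at least double. By Rolle's theorem, its fourth derivative $p^{(4)}-24\kappa$ vanishes somewhere in $[-1,2]$. Hence $\kappa\le0$ and $p'(1)\ge c'(1)$.

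Since $p'(1)=\nabla f(z)\cdot(z-x^*)$, the inequality follows. If $f(z)>f(x^*)$, then $p'(1)$ is a positive integer, so $x^*$ satisfies (1). ∎

## C Missing Proofs in Section 4

### C.1 Hardness on unbounded polyhedra

We reduce from *positive 1-in-3 SAT*, which is NP-complete [GJ79, problem LO4]. The input is a non-empty family of distinct three-element subsets of $[\nu]$, called clauses. The question is whether some 0/1 assignment to $[\nu]$ gives the value $1$ to exactly one element of each clause.

The first lemma expresses a clause by a recurrence of the form

$$w_{k+3}=\alpha w_{k+2}+\beta w_{k+1}+w_k. \tag{3}$$

As the last coefficient is $1$, integers $\alpha,\beta,w_0,w_1,w_2$ determine an integer $w_k$ for every $k\in\mathbb Z$. We write $\Phi_N$ for the $N$-th cyclotomic polynomial, $\mu$ for the Möbius function and $\varphi$ for Euler's function.

**Lemma C.1.** *Let $N>1$ have no prime factor below $11$, let $t\ge82$ be an integer, and let $e_1,e_2,e_3$ be residues modulo $N$. In time polynomial in $N$ and $\log t$ we can compute integers $\alpha,\beta,\gamma,w_0,w_1,w_2$ such that the sequence (3) satisfies, for all $k\in\mathbb Z$,*

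$$w_k\equiv\gamma\pmod{\Phi_N(t)}\iff k\bmod N\in\{e_1,e_2,e_3\}.$$

*Proof.* We first build the sequence in $\mathbb Z[\zeta]$, where $\zeta$ is a primitive $N$-th root of unity. Put $z_j=\zeta^{e_j}$ and

$$\pi(X)=\prod_{j=1}^3(X-z_j),\qquad H(X)=X^2+\Big(\sum_j z_j\Big)X+\sum_{i\le j}z_iz_j.$$

In the product $\pi H$, the coefficient of $X^4$ is zero. The coefficient of $X^3$ is $\sum_{i\le j}z_iz_j-(\sum_jz_j)^2+\sum_{i<j}z_iz_j$, which is also zero. So

$$\pi(X)H(X)=X^5-r_2X^2-r_1X-r_0$$

for some $r_0,r_1,r_2\in\mathbb Z[\zeta]$. Define $u_k=\zeta^{3k}-r_1\zeta^{-k}-r_0\zeta^{-2k}$. Then

$$u_k-r_2=\pi(\zeta^k)\cdot\zeta^{-2k}H(\zeta^k). \tag{4}$$

The numbers $\zeta^3,\zeta^{-1},\zeta^{-2}$ have product $1$. They are therefore the roots of a polynomial $X^3-\tilde\alpha X^2-\tilde\beta X-1$ over $\mathbb Z[\zeta]$, and $(u_k)$ satisfies (3) with coefficients $\tilde\alpha,\tilde\beta$.

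We claim that $H(\zeta^k)\neq0$. The number $\zeta^{-2k}H(\zeta^k)$ is $1$ plus a sum of nine $N$-th roots of unity. The average of the Galois conjugates of a root of unity of order $d$ is $\mu(d)/\varphi(d)$. For $d\mid N$ this is at least $-1/10$. So the conjugates of $\zeta^{-2k}H(\zeta^k)$ have average at least $1/10$, which proves the claim. By (4), $u_k=r_2$ holds exactly when $k\bmod N\in\{e_1,e_2,e_3\}$.

Now let $\psi:\mathbb Z[\zeta]\to\mathbb Z/\Phi_N(t)\mathbb Z$ be the ring homomorphism with $\psi(\zeta)=t$. Its kernel is generated by $t-\zeta$. By (4), every conjugate of $u_k-r_2$ has modulus at most $8\cdot10=80$. Every conjugate of $t-\zeta$ has modulus at least $81$. If $\psi(u_k)=\psi(r_2)$, then $(u_k-r_2)/(t-\zeta)$ is an algebraic integer whose norm has modulus less than $1$, so it is zero. Thus $\psi(u_k)=\psi(r_2)$ if and only if $u_k=r_2$.

Take $\alpha,\beta,\gamma,w_0,w_1,w_2$ to represent the images under $\psi$ of $\tilde\alpha,\tilde\beta,r_2,u_0,u_1,u_2$. Then $w_k$ represents $\psi(u_k)$ for all $k$. Each of the six numbers is a fixed polynomial in powers of $t$, reduced modulo $\Phi_N(t)=\prod_{d\mid N}(t^d-1)^{\mu(N/d)}$. This gives the time bound. ∎

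The second lemma lets a cubic form recognize the terms of the recurrence.

**Lemma C.2.** *Let $\beta\ge0$ and $\alpha\ge\max\{100,(\beta+1)^2\}$ be integers. Then $G(X)=X^3-\alpha X^2-\beta X-1$ is irreducible over $\mathbb Q$ and has a single real root $\theta>\alpha$. Every positive element of $\mathbb Z[\theta]$ has norm at least $1$. The elements of norm $1$ are exactly the powers $\theta^k$ with $k\in\mathbb Z$.*

*Proof.* The only possible rational roots are $\pm1$, and $G$ is negative at both. So $G$ is irreducible. Since $G(\alpha)<0$, there is a real root $\theta>\alpha$. The other two roots satisfy $\theta'\theta''=1/\theta$ and $\theta'+\theta''=-(\beta+1/\theta)/\theta$. Hence

$$(\theta'-\theta'')^2=\frac{(\beta+1/\theta)^2}{\theta^2}-\frac4\theta\le-\frac3\theta. \tag{5}$$

So $\theta'$ and $\theta''$ are complex conjugates of modulus $\theta^{-1/2}$.

For $\xi\in\mathbb Z[\theta]$, write $\xi',\xi''$ for its images under the two complex embeddings. The norm of $\xi$ is the integer $\xi|\xi'|^2$, which has the sign of $\xi$. In particular, positive elements have norm at least $1$. The elements of norm $1$ are positive and include $\theta$. They form a group, since the characteristic polynomial of such an element expresses its inverse as an integer polynomial in the element.

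For $\eta\in\mathbb Z[\theta]$ let

$$V(\eta)=|(\eta-\eta')(\eta-\eta'')(\eta'-\eta'')|.$$

If $\eta$ is irrational, then $(1,\eta,\eta^2)$ is obtained from $(1,\theta,\theta^2)$ by a non-singular integer matrix. Comparing Vandermonde determinants and using (5),

$$V(\eta)\ge V(\theta)\ge(\theta-1)^2\sqrt{3/\theta}\ge\theta^{3/2}.$$

Suppose that $\eta$ has norm $1$ and $1<\eta\le\theta^{1/2}$. It is irrational, since a rational $\eta$ has norm $\eta^3$. Also $|\eta'|=\eta^{-1/2}<1$, so

$$V(\eta)\le(2\eta)^2\cdot2\eta^{-1/2}\le8\theta^{3/4}<\theta^{3/2}.$$

This is a contradiction, so no such $\eta$ exists.

Finally, let $\xi$ have norm $1$. For some $k$, the element $\xi\theta^{-k}$ lies in $[\theta^{-1/2},\theta^{1/2}]$. This element or its inverse lies in $[1,\theta^{1/2}]$, and therefore equals $1$. So $\xi=\theta^k$. ∎

**Theorem 4.1 (restated).** *The threshold problem for cubic polynomials is NP-hard for $n=3$, even if $P$ is given by three inequalities and the minimum is attained.*

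*Proof.* We encode the formula by a recurrence, and then the recurrence by a cubic.

*The recurrence.* Let $q_1,\dots,q_\nu$ be the first $\nu$ primes that are at least $11$. They are polynomially bounded in $\nu$. Put $t=q_1\cdots q_\nu$, which exceeds $82$ since $\nu\ge3$.

For a clause $c$, let $N_c=\prod_{i\in c}q_i$ and $D_c=\Phi_{N_c}(t)$. Apply Lemma C.1 with the three residues modulo $N_c$ that are $1$ modulo one of its primes and $0$ modulo the other two.

The moduli $D_c$ are pairwise coprime. Indeed, let a prime $p$ divide $D_c$. Then $p$ divides $t^{N_c}-1$, so it divides neither $t$ nor its divisor $N_c$. Hence $X^{N_c}-1$ has no repeated root modulo $p$, and the root $t$ of $\Phi_{N_c}$ has order exactly $N_c$ modulo $p$. Thus $p$ determines $N_c$, and $N_c$ determines $c$.

Let $D=\prod_cD_c$. Then $D>100$, since $D_c\ge(t-1)^{\varphi(N_c)}$. By the Chinese remainder theorem we find integers $\alpha,\beta,\gamma,w_0,w_1,w_2$ that agree with the data of each clause $c$ modulo $D_c$. We choose $\alpha\in[D^2,D^2+D)$ and the other five in $[0,D)$. They have polynomial bit length, and $\alpha,\beta$ satisfy the assumptions of Lemma C.2.

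The congruence $w_k\equiv\gamma\pmod D$ now says that in every clause $c$, the three residues $k\bmod q_i$ with $i\in c$ are $1,0,0$ in some order. Such a $k$ gives a satisfying assignment. Conversely, a satisfying assignment prescribes $k$ modulo $t$. Therefore the following are equivalent:

1. The formula is satisfiable.
2. $w_k\equiv\gamma\pmod D$ for some $k\in\mathbb Z$.
3. $w_k\equiv\gamma\pmod D$ for some $k\ge2$.

*The cubic.* Let $\theta$ be as in Lemma C.2. For $y\in\mathbb Z^3$ put $\xi(y)=y_0+y_1\theta+y_2\theta^2$. Its norm is the integer cubic form

$$\operatorname{Nm}(y)=\det(y_0I+y_1T+y_2T^2),$$

where $T$ is the companion matrix of $G$. Consider the constraints

$$y_0\ge0,\qquad y_1\ge0,\qquad y_2\ge1,\qquad w_0y_0+w_1y_1+w_2y_2\equiv\gamma\pmod D. \tag{6}$$

The powers of $\theta$ satisfy (3). Hence the linear map $\xi(y)\mapsto w_0y_0+w_1y_1+w_2y_2$ sends $\theta^k$ to $w_k$ for every $k\in\mathbb Z$.

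Every solution of (6) has $\xi(y)>0$, and so $\operatorname{Nm}(y)\ge1$. If $\operatorname{Nm}(y)=1$, then $\xi(y)=\theta^k$ by Lemma C.2. The congruence in (6) then gives statement 2.

Conversely, assume statement 3. The coordinates of $\theta^2$ are $(0,0,1)$, and multiplication by $\theta$ acts as

$$(y_0,y_1,y_2)\mapsto(y_2,\ y_0+\beta y_2,\ y_1+\alpha y_2).$$

This map preserves the three inequalities in (6). So the coordinates of $\theta^k$ solve (6) and have norm $1$. We conclude that the formula is satisfiable if and only if (6) has a solution with $\operatorname{Nm}(y)\le1$.

*Removing the congruence.* The integer solutions of the congruence form either the empty set or a set $a+B\mathbb Z^3$, with $a$ integral and $B$ a non-singular integer matrix. This description is computable in polynomial time by the Hermite normal form [Sch86]. If the set is empty, we output a fixed negative instance, such as the constant $2$ on the non-negative orthant with $\tau=1$.

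Otherwise we substitute $y=a+Bx$. We output $f(x)=\operatorname{Nm}(a+Bx)$, the three inequalities of (6), and $\tau=1$. This instance is feasible, because adding a large multiple of $D$ to each coordinate of $y$ preserves the congruence. The objective takes positive integer values on the feasible points, so its minimum is attained. ∎

### C.2 Quartics, continuous variables and the classification

**Theorem 4.2 (restated).** *For a fixed integer quartic form $F$ in $k<n$ variables, minimizing $F$ plus a cubic over the integer points of a polytope is polynomial if $F\le0$, and NP-hard otherwise.*

*Proof.* The fourth derivative of the objective in direction $u$ is $24F(u_1,\dots,u_k)$. If $F\le0$, Theorem 3.6 applies.

Otherwise, by continuity and homogeneity, there is a primitive integer vector $v$ with $F(v)>0$. We adapt the reduction of [DHKW06]. Given positive integers $a,b,c$, it is NP-complete to decide whether $y^2\equiv a\pmod b$ has a solution with $1\le y<c$ [MA78].

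Choose an integer vector $\lambda$ with $\lambda\cdot v=1$, and write $y=\lambda\cdot(x_1,\dots,x_k)$. Impose the constraints

$$(x_1,\dots,x_k)=yv,\qquad 1\le y\le c-1,\qquad -a\le x_{k+1}\le c^2,$$

and set any further variables to zero. Let

$$g=F(v)\big[(y^2-a-bx_{k+1})^2-y^4\big].$$

This is a cubic in $x$. On the polytope, $F+g=F(v)(y^2-a-bx_{k+1})^2$. So an integer point of value at most $0$ exists exactly when the congruence has a solution in the given range. ∎

**Theorem 4.3 (restated).** *A feasible mixed-integer cubic problem on a polytope of fixed dimension can be solved to additive error $\varepsilon$ in time polynomial in $L$ and $\log(1/\varepsilon)$.*

*Proof.* We discretize as in [DHKW08]. Write points as $(x,y)$ with $x$ integral, and let $(x^*,y^*)$ be optimal. Let $\Delta$ be the product of the absolute values of all non-zero minors of the constraint matrix. There are polynomially many minors, so $\Delta$ has polynomial bit length. By Cramer's rule, the vertices of $\{y:(x^*,y)\in P\}$ have coordinates in $\Delta^{-1}\mathbb Z$.

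The point $y^*$ is a convex combination of at most $n+1$ of these vertices. For a positive integer $E$, round the weights to non-negative multiples of $1/E$ with sum $1$, changing each by at most $1/E$. This gives a feasible point $(x^*,\tilde y)$, where $\tilde y$ has coordinates in $(E\Delta)^{-1}\mathbb Z$ and

$$\|\tilde y-y^*\|_\infty\le(n+1)R/E.$$

The coefficients of $f$ give a Lipschitz constant $\Lambda\ge1$ on $[-R,R]^n$, in the maximum norm, of polynomial bit length. Take $E=\lceil(n+1)R\Lambda/\varepsilon\rceil$. Then the best feasible grid point has value within $\varepsilon$ of the minimum. We find it by substituting $y=y'/(E\Delta)$, clearing denominators and applying Theorem 3.6. ∎

**Corollary 4.4 (restated).** *The threshold problem has the complexity shown in the table of Section 1.*

*Proof.* Degree at most three on polytopes is Theorem 3.6. Degree at most three on arbitrary polyhedra in the plane is the theorem of [DHWZ16].

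For degree at most two on arbitrary polyhedra, we use the following result of [DDM17]. If a rational system of linear inequalities and one quadratic inequality has an integer solution, then it has one whose bit length is bounded by a fixed polynomial in the input length. We may therefore add box constraints of polynomial bit length and apply Theorem 3.6.

Hardness in degree three for $n\ge3$ is Theorem 4.1, with any extra variables set to zero. Hardness in degree at least four for $n\ge2$ is the reduction in Theorem 4.2 with $F=x_1^4$. ∎

## References

- [AH26] C. Ari and R. Hildebrand. Preprints on integer quadratic programming, 2026. Cited from memory.
- [AZ22] A. A. Ahmadi and J. Zhang. Complexity aspects of local minima and related notions. *Adv. Math.*, 2022.
- [BDH23] D. Bienstock, A. Del Pia and R. Hildebrand. Complexity, exactness, and rationality in polynomial optimization. *Math. Program.*, 2023.
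- [BO17] A. Basu and T. Oertel. Centerpoints: a link between optimization and convex geometry. *SIAM J. Optim.*, 2017.
- [BP02] V. Blondel and N. Portier. The presence of a zero in an integer linear recurrent sequence is NP-hard to decide. *Linear Algebra Appl.*, 2002.
- [CHKM92] W. Cook, M. Hartmann, R. Kannan and C. McDiarmid. On integer points in polyhedra. *Combinatorica*, 1992.
- [CLS+11] W. Chen, P. Lu, X. Sun, B. Tang, Y. Wang and Z. A. Zhu. Optimal pricing in social networks with incomplete information. *WINE*, 2011. Preprint on arXiv, 2010.
- [DDM17] A. Del Pia, S. S. Dey and M. Molinaro. Mixed-integer quadratic programming is in NP. *Math. Program.*, 2017.
- [DHKW06] J. A. De Loera, R. Hemmecke, M. Köppe and R. Weismantel. Integer polynomial optimization in fixed dimension. *Math. Oper. Res.*, 2006.
- [DHKW08] J. A. De Loera, R. Hemmecke, M. Köppe and R. Weismantel. FPTAS for optimizing polynomials over the mixed-integer points of polytopes in fixed dimension. *Math. Program.*, 2008.
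- [DHWZ16] A. Del Pia, R. Hildebrand, R. Weismantel and K. Zemmer. Minimizing cubic and homogeneous polynomials over integers in the plane. *Math. Oper. Res.*, 2016.
- [DW14] A. Del Pia and R. Weismantel. Integer quadratic programming in the plane. *SODA*, 2014.
- [GJ79] M. R. Garey and D. S. Johnson. *Computers and Intractability*. Freeman, 1979.
- [Har89] M. Hartmann. *Cutting Planes and the Complexity of the Integer Hull*. PhD thesis, Cornell University, 1989.
- [HL83] A. C. Hayes and D. G. Larman. The vertices of the knapsack polytope. *Discrete Appl. Math.*, 1983.
- [HWZ16] R. Hildebrand, R. Weismantel and K. Zemmer. An FPTAS for minimizing indefinite quadratic forms over integers in polyhedra. *SODA*, 2016.
- [KP00] L. Khachiyan and L. Porkolab. Integer optimization on convex semialgebraic sets. *Discrete Comput. Geom.*, 2000.
- [Len83] H. W. Lenstra, Jr. Integer programming with a fixed number of variables. *Math. Oper. Res.*, 1983.
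- [Lok15] D. Lokshtanov. Parameterized integer quadratic programming: variables and coefficients. Preprint, 2015.
- [MA78] K. Manders and L. Adleman. NP-complete decision problems for binary quadratics. *J. Comput. Syst. Sci.*, 1978.
- [Mat02] J. Matoušek. *Lectures on Discrete Geometry*. Springer, 2002.
- [Sch86] A. Schrijver. *Theory of Linear and Integer Programming*. Wiley, 1986.
- [SM73] L. Stockmeyer and A. Meyer. Word problems requiring exponential time. *STOC*, 1973.
- [VGZC20] S. Veselov, D. Gribanov, N. Zolotykh and A. Chirkov. A polynomial algorithm for minimizing discrete convic functions in fixed dimension. *Discrete Appl. Math.*, 2020.
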